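# A Chain Level Bound on Lipschitz Constants in the Homotopy Groups of Spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1951, J.-P. Serre proved that the groups $\pi_m(S^n)$, $m>n$, are finite apart from the Hopf invariant. M. Gromov later asked how large the Lipschitz constant of a map between unit spheres must be in order to represent a given class. For torsion classes, the available upper estimate has been a tower of exponentials in the dimensions. We prove that every torsion class in $\pi_m(S^n)$ has a representative with Lipschitz constant at most $2^{m^c}$, and that an absolute constant suffices when $n\ge (m-n+1)^c$. The proof replaces acyclic model arguments by explicit chain homotopies, built from the join formula that Brumfiel, Medina-Mardones and Morgan used to prove the Adem relations.

## 0. Introduction

The aim of this paper is to bound, in terms of the dimensions, the Lipschitz constants needed to represent torsion in the homotopy groups of spheres. The construction has three ingredients. The first is the closed formula of [4] for a chain homotopy between two maps into a MacLane model. It yields small models for the chains on Eilenberg–MacLane spaces, with singly exponential norms. The second is a counting argument which keeps the norms singly exponential in a tower of fibrations. The third is a form of the Hurewicz theorem which turns a chain contraction into a Lipschitz map.

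This introduction recalls the problem, states the results, and describes the proofs.

### 0.1 Lipschitz Constants

**0.1.1** All spheres carry the unit round metric. For $m>n\ge2$, let $L(m,n)$ be the infimum of the numbers $L$ such that every torsion class in $\pi_m(S^n)$ contains an $L$-Lipschitz map.

The study of such constants goes back to Gromov [12], [13]. Classes of infinite order are detected by integrals of differential forms, and these can be estimated. Torsion classes are not detected in this way. They are finite in number for each $m$ and $n$, so the problem is to find how $L(m,n)$ depends on the dimensions.

Optimal constants are known for some special classes, such as the Hopf maps; see [18]. The general theorems of [10] and [7] concern a fixed dimension and take their constants from finiteness arguments. The upper estimate recorded in the recent account [8] is a tower of exponentials, suggested by an argument of Gromov.

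**0.1.2** We recall two lower bounds, neither of which we claim as new. Let $f\colon S^m\to S^n$ be essential and $L$-Lipschitz.

By the Borsuk–Ulam theorem, $f(x)=f(-x)$ for some $x$. Since $f$ is onto, $L\ge2$.

Next, let $P_t$ be the heat semigroup of $S^m$, applied to the coordinates of $f$. The local Poincaré inequality [1, §4.7] gives $1-|P_tf|^2\le nL^2/(m-1)$. If the right side were less than 1, then $P_tf/|P_tf|$ would be a null-homotopy. Hence $L\ge\sqrt{(m-1)/n}$. In particular, $L(m,n)$ is unbounded for fixed $n$.

### 0.2 Upper Bounds

**0.2.1** Our first result replaces the tower by a single exponential.

**THEOREM 0.1.** *There is an absolute constant $c$ such that $L(m,n)\le 2^{m^c}$ for all $m>n\ge2$.*

By simplicial approximation, every torsion class is therefore represented by a simplicial map to $\partial\Delta^{n+1}$ from a sphere with $2^{m^{O(1)}}$ simplices.

**0.2.2** Our second result settles the problem, up to an absolute factor, when the dimension exceeds a fixed power of the stem.

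**THEOREM 0.2.** *There are absolute constants $C$ and $c$ such that $L(m,n)\le C$ whenever $m>n\ge(m-n+1)^c$.*

Thus one Lipschitz constant serves for all the positive stable stems, after polynomially many suspensions.

**0.2.3** By §0.1.2, some restriction on $m$ is necessary in Theorem 0.2. Outside its range we do not determine the order of $L(m,n)$. In particular, we do not know whether $L(m,3)$ is bounded by a polynomial. We have not computed the constants.

### 0.3 Explicit Chain Homotopies

**0.3.1** In [4], two equivariant chain maps into a MacLane model $EG$ are connected by a specific homotopy: apply one map to a front face, the other to the back face, and join the results. There the formula produces cochains whose coboundaries are Adem relations. We use it because it bounds the norm of the homotopy directly by the norms of the two maps. From three instances of the formula we assemble a chain contraction, below degree $m$, of a space that carries the torsion of $\pi_m(S^n)$ as its first homology.

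**0.3.2** At two places the obvious induction raises the previous bound to a power, and so loses a second exponential. One is the passage up a tower of fibrations. There we work from the fibre outwards and count terms with a potential function. The other is the Hurewicz theorem. There we never contract a skeleton inside the space. We deform only the map to the sphere.

**0.3.3** The perturbation method is due to Shih [22] and R. Brown [3]. Its use on towers of Eilenberg–MacLane spaces follows the effective homology of Rubio and Sergeraert [20]. In fixed dimension that method was analyzed in [6], and an effective Hurewicz theorem was given in [11]. Neither paper estimates the dependence on the dimension. The deduction of Theorem 0.2 uses Gromov's idea [14] of wrapping a large manifold around a Clifford torus, with random frequencies as in [19].

## 1. Chain Complexes and Joins

In this section we fix a way of measuring operators and recall the perturbation lemma. We then state the join formula over $\mathbb Z$ and give its three applications.

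### 1.1 Tame Operators

**1.1.1** Fix $m\ge4$ and set $e=((m+2)!)^{3m}$. The symbol $\mathsf p$ denotes a quantity bounded by an absolute polynomial in $m$, which may change from line to line. Thus $e\le2^{\mathsf p}$.

We write $N_*(Z)$ for normalized integral chains, with the non-degenerate simplices as basis. The face of a simplex $z$ on the vertices $i,\dots,j$ is $z[i,j]$. We call step $i$ of $z$, from vertex $i$ to vertex $i+1$, *active* if $z\notin\operatorname{im}s_i$.

**1.1.2** Each of our complexes has a basis, hence an $\ell^1$ norm $\|\cdot\|$. Each basis element $x$ will also have a *size* $|x|\ge1$. The size of a tuple or a tensor is the largest size of its entries.

An operator $T$ is *tame* if, for every basis element $x$, we have $\|Tx\|\le(2|x|)^{\mathsf p}$ and every basis element occurring in $Tx$ has size at most $2^{\mathsf p}|x|$. Over $\mathbb Q$ we also require $e^{\mathsf p}T$ to be integral.

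A sum of $2^{\mathsf p}$ composites, each of at most $\mathsf p$ uniformly tame operators, is tame. This rule enlarges the polynomial, and we apply it only a bounded number of times in succession.

A complex is *small* if its basis elements have size 1 and at most $2^{\mathsf p}$ of them have degree $\le m+2$.

**1.1.3** A *domination* $(f,g,h)\colon C\Rightarrow M$ consists of chain maps $f\colon C\to M$ and $g\colon M\to C$, and an operator $h$ with $\partial h+h\partial=1-gf$. A retract is the case $h=0$. Dominations compose by the formula $(f'f,\ gg',\ h+gh'f)$.

A domination is *tame* if $f$ and $h$ are tame in degrees $\le m+1$, and $g$ and $\partial_M$ are tame in degrees $\le m+2$. The formulae below respect these ranges.

**LEMMA 1.1** ([3], [22]; in this form [9]). *Let $(f,g,h)\colon C\Rightarrow M$. Suppose that $\partial+\delta$ is another differential on $C$ and that $\delta h$ is locally nilpotent. Put $S=\sum_{k\ge0}(-\delta h)^k\delta$. Then*
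$$(f-fSh,\ \ g-hSg,\ \ h-hSh)\colon\ (C,\partial+\delta)\Rightarrow(M,\partial+fSg).$$

*Proof.* We have $S\partial+\partial S+SgfS=0$, as one sees on multiplying by $1+\delta h$ on the left and by $1+h\delta$ on the right. Also $\delta(1-hS)=S=(1-Sh)\delta$. The required identities follow by substitution. ∎

### 1.2 The Join Formula

**1.2.1** For a set $V$, the MacLane model $EV$ has all tuples $(v_0,\dots,v_r)$ as $r$-simplices. The join $*$ concatenates tuples. The following is the signed version of [4, §1.1.6].

**LEMMA 1.2.** *Let $\phi,\psi\colon N_*(Z)\to N_*(EV)$ be chain maps preserving the augmentation $\epsilon$. For an $r$-simplex $z$ put*
$$J(z)=\sum_{j=0}^r(-1)^j\,\phi(z[0,j])*\psi(z[j,r]).$$
*Then $\partial J+J\partial=\psi-\phi$. If $\phi$ and $\psi$ are equivariant, so is $J$.*

*Proof.* The operator $\mu(a\otimes b)=(-1)^{\deg a}a*b$ satisfies $(\partial\mu+\mu\partial)(a\otimes b)=\epsilon(a)b-\epsilon(b)a$. Compose it with $\phi\otimes\psi$ and the Alexander–Whitney diagonal. ∎

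**1.2.2** The first application is to products. Take $Z=\Delta^r$ and $V=\{0,\dots,r\}^D$. Let $\phi$ be the diagonal, and let $\psi=EZ\circ AW\circ\phi$, where $AW$ and $EZ$ are the $D$-fold Alexander–Whitney and shuffle maps.

The terms of $J$ are increasing sequences in the product order, so they lie in $(\Delta^r)^D$. The formula is natural for monotone maps. Hence $(AW,EZ,-J)$ is a domination of the chains on the diagonal of any $D$-fold simplicial set or abelian group by the total complex; compare [5]. The same holds for unnormalized chains.

In degree $r$ each of these operators has at most $(r+1)D^r$ terms. So we may allow $D$ to be as large as $2^{\mathsf p}$.

For $D=2$, each term of $J$ has the vertices
$$(0,0),\dots,(j,j),\quad\text{followed by a lattice path from }(j,t)\text{ to }(t,r), \tag{1.1}$$
for some $j\le t\le r$.

We also use the normalization theorem [17, VIII.6]. The projection from unnormalized to normalized chains has a natural section which is a homotopy inverse. In our range of degrees, the section and the homotopy are sums of $2^{\mathsf p}$ simplicial operators.

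**1.2.3** The other two applications are to a cyclic group $\Pi$. Take $Z=E\Pi$ and $\phi=1$, and pass to the quotient $B\Pi$.

For $\Pi=\mathbb Z$, let $\psi$ fix the vertices, send $(v,w)$ to the signed sum of the edges $(i,i+1)$ on the path from $v$ to $w$, and vanish in higher degrees. The size of a simplex of $B\mathbb Z$ is the larger of 1 and its diameter. We obtain a tame domination of $N_*(B\mathbb Z)$ by its homology $\bigwedge^*\mathbb Z$.

For $\Pi$ finite of order dividing $e$, all sizes are 1. Let $\psi$ send each vertex to the average of all vertices, and vanish in higher degrees. We obtain a tame domination $N_*(B\Pi)\otimes\mathbb Q\Rightarrow\mathbb Q$.

## 2. Eilenberg–MacLane Spaces

In this section we dominate the chains on $K(\pi,q)$ by a small complex. We use the bar construction only once, so there is no induction on $q$.

### 2.1 A Retraction

**2.1.1** The $r$-simplices of $K(\pi,q)$ are the normalized $q$-cocycles on $\Delta^r$, which we regard as alternating functions of vertices. We assume $q\ge2$, so the 1-skeleton is a point.

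Call $\pi$ *allowed* if it is $\mathbb Z$, or a finite abelian group killed by $e$ with at most $2^{\mathsf p}$ generators. The size of an integral cocycle is the largest of 1 and its absolute values. For finite $\pi$ all sizes are 1.

**2.1.2** Let $\Gamma=K(\pi,q-1)$. The bisimplicial set $B\Gamma$ consists, in bidegree $(a,r)$, of the 1-cocycles on $\Delta^a$ with values in the group $\Gamma_r$. Define simplicial maps $K(\pi,q)\to\operatorname{diag}B\Gamma\to K(\pi,q)$, written $y\mapsto z$ and $z\mapsto y$, by
$$z(i,j)(\sigma)=y(i*\sigma)-y(j*\sigma),\qquad y(v_0,\dots,v_q)=z(v_0,v_1)(v_1,\dots,v_q).$$
The first formula gives a cocycle in $\sigma$ because $y(i*\partial\rho)=y(\rho)$. The second is a cup product. The composite is the identity, since $y$ is alternating.

A cocycle in $\Gamma_r$ is freely determined by its values on the faces containing vertex 0, and its other values are signed sums of these. So, for allowed $\pi$ and $r\le m+2$, the group $\Gamma_r$ is a product of at most $2^{\mathsf p}$ cyclic groups $\Pi_i$. Passing to these coordinates changes sizes by a factor of at most $\mathsf p$.

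### 2.2 Small Models

**2.2.1** Here is the result of this section.

**THEOREM 2.1.** *Let $A=K(\pi,q)$, with $\pi$ allowed and $q\ge2$. Then $N_*(A)$ is tamely dominated by a small complex. Over $\mathbb Q$ it is tamely dominated by a small complex with at most one generator in each degree, and by $\mathbb Q$ if $\pi$ is finite.*

*Proof.* By §2.1.2 and §1.2.2, $N_*(A)$ is tamely dominated by the total complex $\bigoplus_rN_*(B\Gamma_r)$, unnormalized in the $r$ direction.

Omit for the moment the differential $\delta$ in that direction. By §1.2.2, each summand is tamely dominated by $\bigotimes_iN_*(B\Pi_i)$. If $\pi$ is finite and we work over $\mathbb Z$, this complex is already small.

In the other cases we take the tensor product of the dominations of §1.2.3, with homotopy $\sum_i(gf)^{\otimes(i-1)}\otimes h\otimes1$. This is tame, because a basis tensor has at most $m+2$ factors of positive degree, and $f$ and $g$ are the identity in degree 0.

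Now restore $\delta$ by Lemma 1.1. It lowers $r$ and the homotopy preserves $r$, so the series has at most $m+2$ terms. This proves the integral statement.

For $\pi=\mathbb Z$ the resulting complex is $\bigoplus_{a,r}\bigwedge^a\Gamma_r$. Since $\bigwedge^a\Gamma_r=H_a(B\Gamma_r)$, the first term $f\delta g$ of its differential is the simplicial differential of $\bigwedge^a\Gamma$. The other terms raise $a$.

Over $\mathbb Q$, with denominator $a!$, the simplicial group $\bigwedge^a\Gamma$ is a retract of $\Gamma^{\otimes a}$. The normalized complex of the abelian group $\Gamma$ has rank one. So §1.2.2 dominates the complex $\bigwedge^a\Gamma$ by a single generator, of total degree $aq$. Restore the terms that raise $a$ by one more use of Lemma 1.1.

For finite $\pi$ over $\mathbb Q$, only the part $a=0$ is present. It is the unnormalized complex of a point, which is dominated by $\mathbb Q$. ∎

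## 3. Towers of Fibrations

In Subsections 3.1 and 3.2 we extend Theorem 2.1 to towers of principal fibrations over a sphere. In Subsection 3.3 we apply this to a highly connected tower. Throughout, $3\le n<m$.

### 3.1 Regular Cocycles

**3.1.1** Put $P_0=A_0=\Delta^n/\partial\Delta^n$, with all sizes 1. Given $P_{l-1}$ and a normalized cocycle $\kappa_l$ of degree $q_l+1$ with values in $\pi_l$, define $P_l$ as follows. An $r$-simplex is a pair $(x,u)$, where $x$ is an $r$-simplex of $P_{l-1}$ and $u$ is a cochain on $\Delta^r$ with $du=x^*\kappa_l$. This is the principal fibration classified by $\kappa_l$, with fibre $A_l=K(\pi_l,q_l)$.

Joining with vertex 0 gives one solution $u$, namely $\sigma\mapsto x^*\kappa_l(0*\sigma)$. Subtracting it from $u$ leaves a simplex $y_l$ of $A_l$. So the simplices of $P=P_s$ are tuples $(y_0,\dots,y_s)$.

All degeneracies, and all faces but $d_0$, act coordinatewise. The face $d_0$ adds to $d_0y_l$ the cocycle
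$$\sigma\mapsto x^*\kappa_l(0*\sigma-1*\sigma)=x^*\kappa_l(0*1*\partial\sigma). \tag{3.1}$$

**3.1.2** Let $Y_l\subset P$ be the simplicial subset on which $y_0,\dots,y_{l-1}$ are at the base point $o$. Thus $Y_0=P$, $Y_{s+1}$ is a point, and $Y_l=A_l\times Y_{l+1}$ as graded sets.

Call a homomorphism $\kappa$ defined on $N_*(P)$ *regular* if, for every $l$ and every $(a,y)\in Y_l$ with $a\in\operatorname{im}s_0$, we have $\kappa(a,y)=\kappa(o,y)$.

The tower is *admissible* if:

- $s\le m$, each $\pi_l$ is allowed, and each $q_l\ge2$;
- each $\kappa_l$ is regular on $P_{l-1}$;
- $d_0$ multiplies sizes by at most $2^{\mathsf p}$.

Formula (3.1) involves only faces containing the vertices 0 and 1. Therefore, in an admissible tower, *the operators $d_0$ of $Y_l$ and of the product $A_l\times Y_{l+1}$ agree on $(a,y)$ whenever $a\in\operatorname{im}s_0$.*

### 3.2 Counting Terms

**3.2.1** Fix an admissible tower, and work over either $\mathbb Z$ or $\mathbb Q$. Let $M_l$ be the complex that Theorem 2.1 gives for $A_l$, and let $M_0=N_*(A_0)$.

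For a simplex $x$ of $P$, let $\nu_i(x)$ be the number of active steps of $(y_0,\dots,y_i)$. We will also meet tensors of a simplex of $Y_l$ with basis elements of $M_t$ or $N_*(A_t)$, for indices $t<l$. For these, add to $\nu_i$ the degrees of the factors with $t\le i$.

**LEMMA 3.1.** *There are dominations*
$$(f_l,g_l,h_l)\colon N_*(Y_l)\Rightarrow\big(M_l\otimes N_*(Y_{l+1}),\ \partial+t_l\big),$$
*tame uniformly in $l$, with the following properties.*

*(i) For each $i\ge l$, the maps $f_l$ and $g_l$ do not raise $\nu_i$, the homotopy $h_l$ raises it by at most 1, and $t_l$ lowers it by at least 1.*

*(ii) If $a\in\operatorname{im}s_0$ or $a=o$, then $f_l(a,y)=b_l\otimes y$, for a fixed $b_l\in M_l$ of degree 0.*

*Proof.* Write $A=A_l$ and $Y=Y_{l+1}$. The differential of $N_*(Y_l)$ is that of $N_*(A\times Y)$ plus $\delta$, the difference of the two operators $d_0$. Let $(AW,EZ,h)$ be the domination of §1.2.2.

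The maps $AW$ and $EZ$ do not raise any $\nu_i$. Consider a term (1.1) of $h(x)$. Apart from the jump from $(j,j)$ to $(j,t)$, its steps correspond bijectively to the steps of $x$, and inactive steps remain inactive. The jump does not move the first coordinate. So $h$ raises each $\nu_i$ by at most 1, and does not raise $\nu_l$.

By §3.1.2, $\delta(a,y)=0$ unless step 0 of $a$ is active. In that case both operators $d_0$ lower every $\nu_i$ with $i\ge l$. Hence Lemma 1.1 applies, with a series of at most $m+2$ terms. It gives a tame domination satisfying (i), by $N_*(A)\otimes N_*(Y)$ with differential $\partial+t$, where
$$t=AW\sum_k(-\delta h)^k\,\delta\,EZ.$$

We claim that $t$ lowers the degree in $N_*(A)$ by at least 2. This is clear for the terms with $k\ge1$. It remains to examine the part of $AW\delta EZ(a\otimes y)$ of first degree $p-1$, where $p=\deg a$. Since $N_1(A)=0$, we may assume $p\ge3$.

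Only the shuffle $x$ that takes all $p$ steps of $a$ first can contribute. It contributes $d_0a\otimes(y'-y)$, where $y'$ is the back face of the $Y$ coordinate of the twisted face $d_0x$. Let $\bar x$ be obtained from $x$ by deleting the vertices $2,\dots,p-1$, which is done coordinatewise. The $A$ coordinates of $d_0\bar x$ and $d_1\bar x$ are degeneracies of edges, hence trivial. So both faces lie in $Y$, and
$$y'=d_0d_0\bar x=d_0d_1\bar x=d_0s_0y=y.$$
This proves the claim.

Let $(f_A,g_A,h_A)\colon N_*(A)\Rightarrow M_l$ be the given domination. By the claim, $t(h_A\otimes1)$ lowers the degree in $N_*(A)$. So we may tensor this domination with $N_*(Y)$ and perturb it by $t$, again with at most $m+2$ terms. The composite of our two dominations is tame and satisfies (i).

Finally, let $a\in\operatorname{im}s_0$. By (1.1), every term of $h(a,y)$ also has its first coordinate in $\operatorname{im}s_0$, so $\delta h(a,y)=0$. Moreover $AW(a,y)=o\otimes y$, and $h_A(o)\in N_1(A)=0$. This gives (ii), with $b_l=f_A(o)$. ∎

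**3.2.2** We now combine the levels. Applying the rule of §1.1.2 once for each level is not permitted, so we count all the terms at once.

**THEOREM 3.2.** *For an admissible tower there is a tame domination $(F,G,H)$ of $N_*(P)$ by $M_0\otimes\cdots\otimes M_s$, with a perturbed differential. The map $F$ is regular.*

*Proof.* We define dominations $(F_l,G_l,H_l)$ of $N_*(Y_l)$ by descending induction, starting from $(1,1,0)$ for $l=s+1$. Tensor the domination of $N_*(Y_{l+1})$ with $M_l$, perturb by $t_l$, and compose with Lemma 3.1. The series are finite because $t_l$ lowers the degree in $M_l$. Suppressing identity factors,
$$F_l=F_{l+1}\sum_k(-t_lH_{l+1})^kf_l,\qquad G_l=g_l\sum_k(-H_{l+1}t_l)^kG_{l+1},$$
$$H_l=h_l+g_lH_{l+1}\sum_k(-t_lH_{l+1})^kf_l.$$
The differential acquires the term $F_{l+1}\sum_k(-t_lH_{l+1})^kt_lG_{l+1}$.

Expand these operators as signed sums of words in the letters $f_i,g_i,h_i,t_i$. No word occurs twice, since the letters $t_l$ mark its decomposition. If a word contains $w$ letters of type $t$, induction shows that its length is at most $2(w+1)(s-l+1)$.

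To bound $w$, put $\Phi=\nu_0+\cdots+\nu_s$. In our range of degrees, $0\le\Phi\le(s+1)(m+2)$. By Lemma 3.1(i), $f_l$ and $g_l$ do not raise $\Phi$, the letter $h_l$ raises it by at most $s-l+1$, and $t_l$ lowers it by at least $s-l+1$.

It follows by descending induction that a word of $H_l$ changes $\Phi$ by at most $s-l+1-w$. Indeed, each letter $t_l$ loses one more than the adjacent word of $H_{l+1}$ is allowed to gain. In the same way, a word of $F_l$, of $G_l$, or of the added differential changes $\Phi$ by at most $-w$.

So every word with $w>(s+1)(m+3)$ vanishes. The remaining words have length $O(m^3)$ in an alphabet of $O(m)$ uniformly tame letters. A single use of §1.1.2 shows that $(F,G,H)=(F_0,G_0,H_0)$ is tame.

If $a\in\operatorname{im}s_0$ or $a=o$, then $F_l(a,y)=b_l\otimes F_{l+1}(y)$, by Lemma 3.1(ii) and because $t_l$ vanishes in $M_l$-degree 0. Hence $F(a,y)=b_0\otimes\cdots\otimes b_l\otimes F_{l+1}(y)$ for such $(a,y)\in Y_l$. This does not depend on $a$, so $F$ is regular. ∎

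In particular, every cohomology class of $P$ has a regular representative: replace a cocycle $\kappa$ by $\kappa GF$.

### 3.3 A Highly Connected Tower

**3.3.1** We need two classical estimates for $\pi_q(S^n)$ with $n<q\le m$.

First, only primes $p\le m$ divide the order of its torsion subgroup [21]. The $p$-torsion in the homotopy of $S^{2k+1}$ is killed by $p^{2k}$ [16], [24]. The fibration $S^{2k-1}\to\Omega S^{2k}\to\Omega S^{4k-1}$ then shows that $p^{3n}$ kills the $p$-torsion for every $n$.

Second, the group has at most $2^{O(m)}$ generators [15], [2].

So the torsion subgroup is allowed, and so is any abelian extension of it by $\mathbb Z/2$.

**3.3.2** Let $\kappa_1=\iota$ be the fundamental cocycle of $A_0$. Then $P_1$ is the $n$-connected cover of $S^n$, and it carries a tautological cochain $u$ with $du=\iota$.

If $n$ is even, let $\kappa_2=\iota\smile u$. This is a cocycle, since $\iota\smile\iota=0$ on $A_0$. It is regular, since it vanishes when $y_0\in\operatorname{im}s_0$. On $\pi_{2n-1}$ it evaluates to the Hopf invariant up to sign [23], and the image of that invariant has index at most 2.

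By Serre's theorem [21], the space obtained so far has finite homotopy groups. Those in degrees $\le m$ are allowed, by §3.3.1. Its $\pi_m$ maps onto the torsion of $\pi_m(S^n)$.

Now kill the homotopy groups in degrees $n+1,\dots,m-1$, one at a time, choosing regular cocycles by Theorem 3.2. Call the result $P$. The new coordinates are finite and do not affect sizes. The values of $\kappa_1$ and $\kappa_2$ are bounded by $|y_1|+1$. So (3.1) shows that the tower is admissible at every stage, with the same bounds.

**3.3.3** The space $P$ is $(m-1)$-connected and rationally acyclic. We need both facts with estimates.

**THEOREM 3.3.** *There is a tame integral operator $\theta$ with $\partial\theta+\theta\partial=1$ on $N_i(P)$ for $2\le i<m$. Every class in $H_m(P)$ contains a cycle of norm at most $2^{\mathsf p}$ whose simplices have size at most $2^{\mathsf p}$.*

*Proof.* Let $(F',G',H')\colon N_*(P)\otimes\mathbb Q\Rightarrow M'$ be the rational domination of Theorem 3.2. At most two of the groups $\pi_l$ are infinite, so $M'$ has only $O(m^2)$ generators in our range.

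The map $F'G'$ factors through the rational chains of $P$. Hence the equation $\partial\beta'+\beta'\partial=F'G'$ has a solution in degrees $1,\dots,m$. This is a linear system in $\mathsf p$ unknowns. By Cramer's rule, it has a solution whose numerators and common denominator are at most $2^{\mathsf p}$.

The operator $H'(1+G'F')+G'\beta'F'$ is then a contraction in these degrees. Clearing denominators gives an integer $1\le Q\le2^{\mathsf p}$ and a tame integral operator $\theta'$ with
$$\partial\theta'+\theta'\partial=Q\quad\text{in degrees }1,\dots,m. \tag{3.2}$$

Now let $(F,G,H)\colon N_*(P)\Rightarrow M$ be the integral domination. The complex $M$ is small, but its rank is too large for Cramer's rule. We reduce modulo $Q$ instead.

Since $P$ is $(m-1)$-connected, some integral $\beta$ satisfies $\partial\beta+\beta\partial=FG$ in degrees $1,\dots,m-1$. Write $\beta=\beta_0+Q\beta_1$, where the entries of $\beta_0$ lie in $[0,Q)$. Then $\beta_0$ is tame.

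The integral operator $\gamma=\partial\beta_1+\beta_1\partial$ commutes with $\partial$. It is tame in these degrees, because $Q\gamma=FG-\partial\beta_0-\beta_0\partial$. Put
$$\theta=H(1+GF)+G\beta_0F+\theta'G\gamma F.$$
For $2\le i<m$ we obtain, on $N_i(P)$,
$$\partial\theta+\theta\partial=(1-GFGF)+G(FG-Q\gamma)F+QG\gamma F=1.$$

Finally, let $z$ be any $m$-cycle. Write $Fz=z_0+Qz_1$, where the coefficients of $z_0$ lie in $[0,Q)$. Both $z_0$ and $\partial z_1=-\partial z_0/Q$ have norm at most $2^{\mathsf p}$. So the chain $z'=Gz_0+\theta'G\partial z_1$ satisfies the stated bounds. By (3.2), $GFz-z'=\partial\theta'Gz_1$. Hence $z'$ is a cycle homologous to $z$. ∎

### 3.4 A Brief Summary

**3.4.1** Every torsion class of $\pi_m(S^n)$ lifts to $\pi_m(P)=H_m(P)$. There it is represented by a cycle of singly exponential norm. Below degree $m$ we have the tame contraction $\theta$. These facts, and the bound on the sizes of faces, are all that Section 4 uses.

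## 4. Lipschitz Maps

We begin with two geometric tools. In Subsection 4.2 we use them to deform the projection $P\to S^n$ until it is constant on the $(m-1)$-skeleton, which proves Theorem 0.1. In Subsection 4.3 we deduce Theorem 0.2.

### 4.1 Bouquets and Homotopy Extension

**4.1.1** Regard $\Delta^i$, for $2\le i\le m$, as a regular simplex in $\mathbb R^i$ with unit edges and barycenter 0. A *bubble* is a map $\Delta^i\to S^n$ sending the boundary to the base point.

Let $a_t\colon\Delta^i\to\Delta^i$ be affine embeddings whose images have disjoint interiors, and let $u_t$ be bubbles. The associated *bouquet* equals $u_ta_t^{-1}$ on $a_t(\Delta^i)$ and is constant elsewhere. Its *symbol* is the formal sum $\sum\pm u_t$, with signs given by the orientations of the $a_t$.

For $B\ge m$, the bouquet has *complexity* at most $B$ if it has at most $B$ bubbles and all $a_t^{\pm1}$ are $B$-Lipschitz. A formal sum of norm $K$ is the symbol of a bouquet of complexity polynomial in $K$ and $m$. This bouquet may be placed in any ball of radius $1/(8m)$ in $\Delta^i$.

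The following is proved in the appendix.

**GEOMETRIC FACT 1.** *Two bouquets of $\Lambda$-Lipschitz bubbles, with complexity at most $B$ and the same symbol, are joined by a $\Lambda B^{O(1)}$-Lipschitz homotopy relative to the boundary.*

**4.1.2** We extend homotopies over a simplex by the retraction of $\Delta\times I$ onto $\Delta\times0\,\cup\,\partial\Delta\times I$ given, for $x\in\partial\Delta$ and $0\le s\le1$, by
$$(sx,t)\mapsto\begin{cases}(s(1+t)x,\ 0)&\text{if }s(1+t)\le1,\\ (x,\ s(1+t)-1)&\text{otherwise.}\end{cases}$$
In dimensions $\le m$, this retraction and all degeneracy maps are $\mathsf p$-Lipschitz. So extension from a skeleton to the $m$-skeleton multiplies Lipschitz constants by at most $2^{\mathsf p}$. Above dimension $m$ we extend without estimates.

### 4.2 Proof of Theorem 0.1

**4.2.1** For $f\colon|P|\to S^n$ and $R\ge1$, let $\Lambda(f,R)$ be the supremum of the Lipschitz constants of $f$ on the simplices of dimension $\le m$ and size $\le R$.

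**LEMMA 4.1.** *Let $n\le i<m$, and suppose that $f$ sends the $(i-1)$-skeleton to the base point. Then $f$ is homotopic to a map $f''$ sending the $i$-skeleton to the base point, such that for all $R$,*
$$\Lambda(f'',R)\le(2R)^{\mathsf p}\,\Lambda(f,2^{\mathsf p}R).$$

*Proof.* Each $i$-simplex $\sigma$ gives a bubble $f\sigma$, which is constant if $\sigma$ is degenerate. We use chains in $N_i(P)$ as symbols.

Define $c\colon\Delta^{i-1}\times I\to\Delta^i$ in barycentric coordinates by $c(x,t)=(\frac{1-t}2,\frac{1+t}2x)$. For each non-degenerate $(i-1)$-simplex $\rho$, choose a bouquet $U_\rho$ with symbol $-\theta\rho$, supported in the image of $c$. The maps $U_\rho\circ c$ form a homotopy on the $(i-1)$-skeleton from the constant map to itself. Extend it by §4.1.2 to a homotopy from $f$ to a map $f'$.

On an $i$-simplex $\sigma$, the map $f'$ is a bouquet. It consists of a half-size copy of $f\sigma$ and, for each $t$, an affine copy of $U_{d_t\sigma}$ in the cone from the barycenter to face $t$. That copy has orientation $(-1)^t$. So the symbol is
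$$\sigma-\theta\partial\sigma=\partial\theta\sigma.$$

Next let $\tau$ be an $(i+1)$-simplex. Project $\Delta^{i+1}$ onto its face 0, sending vertex 0 to the barycenter of that face. The other faces of $f\tau$ then form a bouquet $S_\tau$, with symbol $d_0\tau-\partial\tau$. Straight lines in $\Delta^{i+1}$ give a homotopy from $S_\tau$ to the bubble $fd_0\tau$, relative to the boundary. Its Lipschitz constant is at most $\mathsf p$ times that of $f\tau$.

Write $\theta\sigma=\sum\varepsilon_k\tau_k$ with $\varepsilon_k=\pm1$. Form a bouquet containing, for each $k$, a copy of $fd_0\tau_k$ with orientation $\varepsilon_k$ and a copy of $S_{\tau_k}$ with orientation $-\varepsilon_k$. Its symbol is $\partial\theta\sigma$, so Fact 1 joins $f'\sigma$ to it. Deform each $S_{\tau_k}$ to $fd_0\tau_k$. The symbol becomes 0, and Fact 1 now gives a null-homotopy.

These null-homotopies are relative to the boundary, so they fit together on the $i$-skeleton. Extending by §4.1.2 gives $f''$.

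Consider a simplex of size $\le R$. Its faces have size at most $2^{\mathsf p}R$. Since $\theta$ is tame, all the bouquets used on those faces have complexity at most $(2R)^{\mathsf p}$, and they involve $f$ only on simplices of size at most $2^{\mathsf p}R$. This gives the estimate. ∎

**4.2.2** Let $n\ge3$. Compose the projection $|P|\to\Delta^n/\partial\Delta^n$ with a $\mathsf p$-Lipschitz map of degree one to $S^n$. The result is constant on the $(n-1)$-skeleton. Apply Lemma 4.1 for $i=n,\dots,m-1$. The bounds multiply, and we obtain a homotopic map $f$, constant on the $(m-1)$-skeleton, with $\Lambda(f,R)\le(2R)^{\mathsf p}$.

Given a torsion class $\alpha$, lift it to $\pi_m(P)$ and represent its Hurewicz image by a cycle $z$ as in Theorem 3.3. The map $f$ factors through $P/P^{(m-1)}$. By the Hurewicz theorem for this quotient, a bouquet with symbol $z$ represents $\alpha$.

This bouquet is a $2^{\mathsf p}$-Lipschitz map $\mathbb R^m\to S^n$, constant outside the unit ball. Stereographic projection transfers it to $S^m$ with bounded distortion.

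For $n=2$, compose maps to $S^3$ with the Hopf map, which is 2-Lipschitz. This completes the proof of Theorem 0.1. ∎

### 4.3 Proof of Theorem 0.2

**4.3.1** We will enlarge the domain until the map is 1-Lipschitz, and then coil the enlarged domain inside a ball of higher dimension. The following is proved in the appendix.

**GEOMETRIC FACT 2.** *For $k,R\ge4$ there are an integer $\ell\le(k\log R)^{O(1)}$ and a smooth map $\varphi\colon\mathbb R^k\to\mathbb R^\ell$ such that*
$$|\varphi|=1,\qquad \tfrac12|v|\le|d\varphi(v)|\le2|v|,\qquad |d^2\varphi(v,v')|\le2|v||v'|,$$
*and $|\varphi(x)-\varphi(x')|\ge\frac15\min(1,|x-x'|)$ whenever $|x|,|x'|\le R$.*

**4.3.2** Put $r=1/100$. For $|x|<R$ and $v\in\mathbb R^\ell$ with $|v|<r$, write $v=v^\perp+d\varphi_x(w)$, where $v^\perp$ is normal to the image of $d\varphi_x$. Define
$$\Theta(x,v)=(y,w)\in\mathbb R^\ell\times\mathbb R^k,\qquad y=\varphi(x)+v^\perp.$$

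**LEMMA 4.2.** *The map $\Theta$ is an open embedding into the ball of radius 2, and $\|d\Theta^{-1}\|$ is bounded by an absolute constant.*

*Proof.* We have $|y|\le1+r$ and $|w|\le2r$. Differentiate the relation $\langle y-\varphi(x),d\varphi_x(\cdot)\rangle=0$ along a curve, and evaluate on $\dot x$. This gives
$$\langle\dot y,d\varphi(\dot x)\rangle=|d\varphi(\dot x)|^2-\langle v^\perp,d^2\varphi(\dot x,\dot x)\rangle\ge(\tfrac14-2r)|\dot x|^2.$$
Hence $|\dot x|\le16|\dot y|$. Differentiating $v=y-\varphi(x)+d\varphi_x(w)$ then bounds $|\dot v|$ by a constant times $|\dot y|+|\dot w|$.

Suppose that $\Theta(x,v)=\Theta(x',v')$, and put $d=|x-x'|$. Then $|\varphi(x)-\varphi(x')|<2r$, so $d<1$. By Taylor's formula at $x$ and at $x'$,
$$d^2/25\le|\varphi(x')-\varphi(x)|^2=\langle\varphi(x')-\varphi(x),\ v^\perp-v'^\perp\rangle\le2rd^2.$$
So $x=x'$, and then $v=v'$. ∎

**4.3.3** Let $j=m-n$ and $k=2j+2$. By Freudenthal's theorem, it suffices to treat the suspensions of a class $\alpha$ in the finite group $\pi_k(S^{j+2})$.

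By §4.2.2 and rescaling, $\alpha$ is represented by a 1-Lipschitz map $f\colon\mathbb R^k\to S^{j+2}$ equal to the south pole for $|x|\ge R/2$, where $\log R\le k^{O(1)}$. Take $\ell$ and $\Theta$ as above.

Let $\omega\colon\mathbb R^{j+2+\ell}\to S^{j+2+\ell}$ be the $\pi$-Lipschitz map that wraps the unit ball once around the sphere and sends its exterior to the south pole. Where $f(x)$ lies in the northern hemisphere, let $g(x)\in\mathbb R^{j+2}$ be its horizontal part, and put
$$\hat f(x,v)=\omega(g(x),200v).$$
Elsewhere let $\hat f$ be the south pole. This map is continuous, since $|g|=1$ over the equator. It represents $\pm\Sigma^\ell\alpha$, has an absolute Lipschitz constant, and has compact support in the domain of $\Theta$.

That domain is convex, so $\Theta$ is isotopic through embeddings to a linear map. Hence $\hat f\circ\Theta^{-1}$, extended by the south pole, also represents $\pm\Sigma^\ell\alpha$. By Lemma 4.2, it is constant outside the ball of radius 2 and has an absolute Lipschitz constant. Transfer it to $S^{k+\ell}$ by stereographic projection.

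Further suspension does not increase a Lipschitz constant that is at least 1. So $L(n+j,n)\le C$ for all $n\ge j+2+\ell$. Since $\ell\le(j+1)^{O(1)}$, this proves Theorem 0.2. ∎

## 5. Geometric Appendix

The two subsections of this appendix prove the two facts used in Section 4.

### 5.1 Moving Bubbles

**5.1.1** The simplex $\Delta^i$ lies in the unit ball and contains the ball of radius $1/(2m)$. So the centers $a_t(0)$ of a bouquet are at distance at least $1/(2B^2)$ from one another and from the boundary.

Put $\eta=B^{-10}$. Choose $3B$ equally spaced points along a diameter of the ball of radius $1/(4m)$. Each center of either bouquet is within $10\eta$ of at most one of these points. So at least $B$ of them are $10\eta$ away from all the centers. Call these points *free*.

**5.1.2** We deform each bouquet by three kinds of moves.

First, shrink each bubble about its center by the factor $\eta/B$. Then use the polar decomposition to deform its linear part to $\eta/B$ times either the identity or the reflection in the first coordinate. During this deformation the singular values stay in $[\eta/B^2,\eta]$, and the orthogonal factor follows a path of length at most $\pi$ in operator norm. Each bubble now lies within $\eta$ of its center.

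Second, translate one bubble at a time along a segment, making detours around the disjoint balls of radius $3\eta$ about the other centers. This is possible because $i\ge2$, and the path has bounded length.

Third, suppose that two copies of a bubble have opposite orientations. Bring one to distance $4\eta$ from the other, in the first coordinate direction. The pair then has the form $u(|x_1-b|,x_2,\dots,x_i)$. The homotopy $u(|x_1-b|+t,x_2,\dots,x_i)$ removes it.

After all cancellations, the two bouquets have the same oriented bubbles. Move these to the same free points. We have used $O(B)$ moves, each $\Lambda B^{O(1)}$-Lipschitz. This proves Geometric Fact 1. ∎

### 5.2 Random Frequencies

**5.2.1** Let $\xi$ be uniform in $[-\sqrt3,\sqrt3]^k$. For unit vectors $v,v'$ and any $z\in\mathbb R^k$,
$$\mathbb E\langle\xi,v\rangle^2=1,\qquad \mathbb E\langle\xi,v\rangle^2\langle\xi,v'\rangle^2\le3,\qquad \mathbb E\cos\langle\xi,z\rangle\le(1+|z|^2)^{-1/2}.$$
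The last bound follows by applying $|\sin t/t|\le(1+t^2/3)^{-1/2}$ in each coordinate.

Take $T$ independent samples $\xi_1,\dots,\xi_T$. The three functions being averaged are bounded, and Lipschitz in $v,v',z$, with constants $O(k^2)$. Apply Hoeffding's inequality on a net of $(kR)^{O(k)}$ parameter values with $|z|\le2R$. For some $T=O(k^5\log(kR))$, we find samples for which all three averages are uniformly within $10^{-3}$ of their expectations.

**5.2.2** Put $\ell=2T$ and
$$\varphi(x)=T^{-1/2}\big(\cos\langle\xi_a,x\rangle,\ \sin\langle\xi_a,x\rangle\big)_{a\le T}.$$
The three averages are $|d\varphi(v)|^2$, $|d^2\varphi(v,v')|^2$, and $1-\frac12|\varphi(x+z)-\varphi(x)|^2$. This gives the bounds on the derivatives.

If $|z|\le\frac14$, Taylor's formula gives $|\varphi(x+z)-\varphi(x)|\ge\frac12|z|-|z|^2\ge\frac14|z|$. If $\frac14\le|z|\le2R$, then
$$|\varphi(x+z)-\varphi(x)|^2\ge2-2\left(\tfrac{17}{16}\right)^{-1/2}-2\cdot10^{-3}>\tfrac1{25}.$$
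This proves Geometric Fact 2. ∎
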